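\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\bB}{\mathbb B}
\newcommand{\bL}{\mathbb L}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bPi}{\mathbf \Pi}
\newcommand{\co}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cK}{\mathcal K}
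\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cG}{\mathcal G}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fF}{\mathfrak F}
\newcommand{\ug}{\mathfrak g}
\newcommand{\sT}{\mathsf T}
\newcommand{\sB}{\mathsf B}
\newcommand{\Fl}{\mathscr F\ell}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\la}{\mathrm{la}}
\newcommand{\rb}{\overline r}
\newcommand{\ho}{\widehat\otimes}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Art}{Art}
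\DeclareMathOperator{\Kum}{Kum}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\KS}{KS}

\begin{document}
\title{Singular skeletons of locally $\Q_p$-analytic representations of $\GL_n(K)$ and the variation of Hodge filtrations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fix a $p$-adic field $K$. Patching attaches a locally $\Q_p$-analytic representation $\pi$ of $\GL_n(K)$ to an $n$-dimensional de Rham representation $\rho$ of $\Gal_K$. Ding conjectured that translating $\pi$ to the most singular block erases the Hodge filtration of $\rho$, and proved this for $\GL_2(\Q_p)$. We prove a local form of the conjecture for arbitrary $n$ and $K$, for the patched cohomology of Harris--Taylor Shimura varieties with large residual image. When the Hodge filtration varies, the translated representations carry a $\GL_n(K)$-equivariant connection. Hence they are constant to all infinitesimal orders, and the subrepresentations generated by the vectors of any fixed radius of analyticity are locally constant. The proof uses global reciprocity to express the Kodaira--Spencer class of $\pi$ through the Chern class of the canonical bundle. It then shows that this Chern class kills the de Rham periods in the singular block.
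\end{abstract}

\tableofcontents

\section{Introduction}

Fix a finite extension $K$ of $\Q_p$ and an integer $n\geq 2$. An $n$-dimensional de Rham representation $\rho$ of $\Gal_K$ is made of a Weil--Deligne representation and a Hodge filtration. The classical local Langlands correspondence sees the first. The locally $\Q_p$-analytic representation $\pi(\rho)$ of $\GL_n(K)$ obtained by patching completed cohomology (cf.\ \cite{CEGGPS}) should see both, and a basic problem is to locate the filtration inside $\pi(\rho)$. Outside $\GL_2(\Q_p)$, most of what is known concerns small subrepresentations: those built from principal series (e.g.\ \cite{Ding3}) and, for $n=2$, the locally $\sigma$-analytic vectors (\cite{QS}).

In \cite{Ding1}, Ding proposed an answer which involves all of $\pi(\rho)$. Let $D$ be the $(\varphi,\Gamma)$-module of $\rho$, let $\mathbf h$ be its Sen weights, and put $\theta=(n-1,\dots,0)$ at each embedding of $K$. Let $\Delta$ be the $(\varphi,\Gamma)$-module of weight $0$ with $\Delta[1/t]=D[1/t]$. It is equivalent to the Weil--Deligne representation of $\rho$. The \emph{singular skeleton} of $\pi(\rho)$ is its translation (cf.\ \cite{JLS}) to the most singular block,
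\[
\pi(\Delta):=\big(\pi(\rho)\otimes_E L(\mathbf h)^\vee\big)[\cZ_K=\chi_{-\theta}].
\]
Here $L(\mathbf h)$ is the algebraic representation of highest weight $\mathbf h$, and $\cZ_K$ is the centre of the enveloping algebra.

\begin{conjecture}[{\cite[Conj.~1.1~(1)]{Ding1}}]\label{conj}
The representation $\pi(\Delta)$ is determined by $\Delta$. In particular, it is independent of the Hodge filtration of $\rho$.
\end{conjecture}

For $\GL_2(\Q_p)$ this is proved in \cite{Ding2}, from Colmez's description of $\pi(\rho)$ and his work on change of weights \cite{Col}. It is closely tied to the Breuil--Strauch conjecture (\cite{DLB}). For general $n$ and trianguline $D$, \cite[Thm.~1.4]{Ding1} exhibits, under some assumptions, a subrepresentation of $\pi(\Delta)$ which is made of principal series and is determined by $\Delta$. The difficulty lies in the remaining constituents, for which no description is available.

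In this paper we study the whole of $\pi(\Delta)$ as the filtration moves. We patch the cohomology of Harris--Taylor Shimura varieties, assuming that $p>2n+2$ and that the global residual representation has large image (Hypothesis \ref{hyp}). This gives a ring $R_\infty$ and, for each point $x$ of it, representations $\rho_x$ of $\Gal_K$ and $\pi_x$ of $\GL_n(K)$.

\begin{theorem}[Lemma \ref{lift}, Theorem \ref{main}, Corollaries \ref{formal} and \ref{analytic}]\label{intromain}
Let $x$ be a point at which $\rho_x$ is de Rham. Every sufficiently small polydisc in the flag variety, centred at the Hodge filtration of $\rho_x$, lifts to a family $y\mapsto x_y$ with $x_0=x$ along which only this filtration varies (Definition \ref{family}). For any such family, let $\pi(\Delta)_y$ be the singular skeleton of $\pi_{x_y}$.

(1) The family $\pi(\Delta)_y$ carries a $\GL_n(K)$-equivariant connection.

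(2) Its restriction to any infinitesimal neighbourhood of $0$ is isomorphic to the constant family with fibre $\pi(\Delta)_0$.

(3) For every radius of analyticity $\eta$, the $\GL_n(K)$-subrepresentation of $\pi(\Delta)_y$ generated by the $\eta$-analytic vectors is independent of $y$, for $y$ close to $0$.
\end{theorem}

There is no condition on $K$, on the weights or on the Weil--Deligne representation. We do not need to know that $\pi_x$ has finite length, or that the patched module is flat over $R_\infty$. We also prove the version with translation at a subset of the embeddings of $K$, which erases the filtrations at these embeddings (compare \cite[\S~4.2.2]{Ding1}).

The theorem is a local form of Conjecture \ref{conj}, and it falls short of the full conjecture. The subrepresentations in (3) exhaust $\pi(\Delta)_y$ as $\eta\to1$, but the neighbourhood we obtain depends on $\eta$. We only compare nearby points of one patched module, so we say nothing about different weights or different global data. Finally, we do not compare our patched module with the one of \cite{CEGGPS}, which is built from definite unitary groups.

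Ding also predicts that $\pi(\rho)$ is a quotient of the wall-crossing $\Theta$, that is, of the translation of $\pi(\Delta)$ back to the block of $\pi(\rho)$, and that the filtration is recorded by the quotient map (\cite[Conj.~1.5]{Ding1}). For infinitesimal variations, the theorem reduces the second prediction to the first.

\begin{corollary}[Corollary \ref{wall}]
The counit $\Theta\to\pi_x$ extends to a map from the constant family with fibre $\Theta$ to the restriction of $(\pi_{x_y})_y$ to any infinitesimal neighbourhood of $0$. This map is surjective if the counit is.
\end{corollary}

We sketch the proof. Let $r$ be the global Galois representation. The localized completed cohomology is $H=r\otimes\Pi$, in a single degree. Cup product with the equivariant Chern class of the canonical bundle is therefore a class $\fc\in\Ext^2(H,H(1))$, for the actions of the Galois group, of $\GL_n(K)$ and of the Hecke operators at the Taylor--Wiles primes. Its leading term is a class
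\[
z\in H^1\big(\Gal_F,\ \ad r(1)\otimes\Ext^1(\Pi,\Pi)\big).
\]
A vector field along our family gives a class $\kappa\in H^1(\Gal_F,\ad r)$, and the local Tate pairings of $\kappa$ with $z$ add up to zero. We show that the pairings at the Taylor--Wiles primes add up to $\pm 2n$ times the Kodaira--Spencer class $\KS$ of $\Pi$. If $v$ and $\bar v$ are the two places with completion $K$ at which the family moves, this gives (Proposition \ref{reciprocity})
\[
2n\cdot\KS=\pm\big(\langle\kappa,z\rangle_v+\langle\kappa,z\rangle_{\bar v}\big).
\]
Since only the filtration varies, $\kappa$ is a Bloch--Kato exponential at $v$ and $\bar v$. So the right hand side only depends on the action of $\fc$ on de Rham periods. Now $\fc$ raises the filtration by one step, because of the Tate twist. In the singular block, geometric Sen theory provides a $B_{\dR}^+$-lattice in the cohomology which has a single Sen weight. Hence $\fc$ acts by zero there, and $\KS$ dies after translation (Proposition \ref{vanishing}).

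The class $z$ is a relative of Flach's classes \cite{Flach}. The link between such classes and derivations of Hecke algebras is due to Mazur (see \cite{Weston}). Over function fields, Chern classes on Hecke stacks are related to adjoint cohomology in \cite{LW}. The geometric Sen theory we use is due to Pan \cite{Pan} and Rodr\'iguez Camargo \cite{RC}; it is combined with translation functors, for another purpose, in \cite{LP}. Patching with ultrafilters is due to Scholze \cite{Sch18}.

\subsection*{Notation}

The coefficient field $E$ is a large enough finite extension of $\Q_p$, with ring of integers $\co_E$ and residue field $\F$. Let $\Sigma_K$ be the set of embeddings $K\hookrightarrow E$, and let $G:=\GL_n(K)$. For $\sigma\in\Sigma_K$, let $\cZ_\sigma$ be the centre of the enveloping algebra of $\mathfrak{gl}_n\otimes_{K,\sigma}E$. We fix a non-empty subset $J\subset\Sigma_K$ and an irreducible algebraic representation $V$ of $\Res^K_{\Q_p}\GL_n$ over $E$. For a locally $\Q_p$-analytic representation $\pi$ of $G$, put
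\[
\sT\pi:=(\pi\otimes_EV)[\cZ_\sigma=\chi_{-\theta}\text{ for all }\sigma\in J].
\]
The singular skeleton is the case $J=\Sigma_K$, $V=L(\mathbf h)^\vee$. As $V$ is arbitrary, the normalization of the weights plays no role below.

We write $\varepsilon$ for the cyclotomic character, and we identify $\Z_p(1)$ with $\Z_pt\subset B_{\dR}^+$. Let $A:=\co_E[[s_1,\dots,s_m]]$, with maximal ideal $\fm_A$, and let $\partial$ be one of the derivations $\partial/\partial s_j$. A sign $\pm$ depends only on conventions.

Extensions and group cohomology are computed in condensed $\co_E$-modules. Smooth representations are regarded as discrete, and the $\Ext$ groups between them as solid modules. Let $\Gamma$ be a profinite group acting on a finite free $A/\fm_A^k$-module $W$, and let $\cX$ be a solid $A/\fm_A^k$-module. Then $R\Gamma(\Gamma,W\otimes\cX)=\RHom(C_\bullet(\Gamma,W^\vee),\cX)$, where $C_\bullet$ is the complex of profinite chains. So identities between homology classes apply to such coefficients. This covers local Tate duality and the global reciprocity law.

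\section{Variations of Hodge filtrations}

We begin on the Galois side. Write $E\langle s\rangle$ for the Tate algebra in $s_1,\dots,s_m$. Consider a representation over $E\langle s\rangle$ whose specializations have constant Hodge--Tate weights and are semi-stable over a fixed finite Galois extension $K'/K$. By \cite{BC} and \cite{Bel}, its modules $D_{\mathrm{st}}^{K'}$ and $D_{\dR}$ are locally free of the expected rank. They commute with base change, tensor products and duals, and $D_{\dR}$ is filtered by direct summands.

\begin{definition}
Such a representation $\rho_A:\Gal_K\to\GL_n(\co_E\langle s\rangle)\subset\GL_n(A)$ is a \emph{$J$-variation} if $D^{K'}_{\mathrm{st}}(\rho_A)$ is isomorphic to the extension of scalars of a $(\varphi,N,\Gal(K'/K))$-module over $E$, in such a way that the filtration is constant at the embeddings $\sigma\notin J$.
\end{definition}

The determinant of a $J$-variation is constant. Duals of $J$-variations, and their twists by constant de Rham characters, are $J$-variations.

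Every de Rham representation $\rho:\Gal_K\to\GL_n(\co_E)$ is the fibre at $s=0$ of a $J$-variation in which $s$ is a coordinate system on any small enough polydisc in the product of the flag varieties at $\sigma\in J$. Indeed, the potentially semi-stable lifting space is smooth over the stack of filtered $(\varphi,N,\Gal(K'/K))$-modules (\cite[\S~3.3]{Kis}). So the tautological family of filtrations lifts to it near $\rho$.

Fix a $J$-variation $\rho_A$. Let $\kappa\in H^1(\Gal_K,\ad\rho_A)$ be the class of $\gamma\mapsto\partial(\rho_A(\gamma))\rho_A(\gamma)^{-1}$.

\begin{lemma}\label{exp}
There is $\delta\in\bigoplus_{\sigma\in J}D_{\dR}(\rho_A)_\sigma\otimes D_{\dR}(\rho_A^\vee)_\sigma$ such that $\kappa=\exp(\delta)$ in $H^1(\Gal_K,\ad\rho_B)$ for every artinian quotient $B$ of $A[1/p]$.
\end{lemma}

\begin{proof}
The substitution $a\mapsto a+\epsilon\partial a$ gives the first order deformation of class $\kappa$. It leaves the $(\varphi,N,\Gal(K'/K))$-module unchanged, and it moves the filtration by $1+\epsilon\delta$ for some endomorphism $\delta$ supported on $J$. By the description of the exponential through extensions of filtered modules (\cite[\S~3]{BK}), this deformation has class $\pm\exp(\delta)$. Change the sign of $\delta$ if needed.
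\end{proof}

Let $\cX$ be a solid $A$-module killed by a power of $\fm_A$. For $z\in H^1(\Gal_K,\ad\rho_A(1)\otimes_A\cX)$, put
\[
\langle\kappa,z\rangle:=\inv\big(\tr(\kappa\cup z)\big)\in\cX.
\]
We need a formula for this pairing which is uniform in $\cX$. Fix topological generators $\gamma_1,\dots,\gamma_g$ of $\Gal_K$, and let $\Phi$ be the discrete free group on them.

\begin{lemma}\label{cycle}
Let $a\geq 0$ be such that $\delta$ has coefficients in $t^{-a}B_{\dR}^+$.

(1) There are continuous linear forms $u_i:t^{-a}B_{\dR}^+/tB_{\dR}^+\to\Q_p$ such that $\sum_iu_i\circ(\gamma_i-1)=0$ and $\sum_iu_i(x\log\varepsilon(\gamma_i))=\mathrm{Tr}_{K/\Q_p}(x)$ for $x\in K$.

(2) Extend $u_i$ by $A$-linearity, and define $\ell_i:\ad\rho_A(1)\to A[1/p]$ by $\ell_i(X\otimes t)=u_i(t\cdot\tr(\delta X))$. There is $b\geq0$ such that the $p^b\ell_i$ take values in $A$ and, for all $\cX$ and $z$,
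\[
p^b\langle\kappa,z\rangle=\pm\sum_i(p^b\ell_i)\big(z(\gamma_i)\big).
\]
\end{lemma}

\begin{proof}
(1) Let $\sB=t^{-a}B_{\dR}^+/tB_{\dR}^+$, with a $\Gal_K$-invariant norm. Evaluation at the $\gamma_i$ embeds the Banach space of continuous cocycles isometrically into $\sB^g$. By Tate's theorem $H^1(\Gal_K,\sB)=K\log\varepsilon$. This is finite dimensional, so the coboundaries are closed. Now apply the Hahn--Banach theorem.

(2) Put $W=\ad\rho_A(1)$. Tate duality identifies $H^1(\Gal_K,\ad\rho_A)$ with $H_1(\Gal_K,W^\vee)$, and $\langle\kappa,-\rangle$ is the cap product with the image $[\kappa]$ of $\kappa$. As $\delta$ is invariant, $\sum_i\ell_i\circ(\gamma_i-1)=0$. So $(\ell_i)_i$ is a $1$-cycle of $\Phi$. It defines a class $[\ell]\in H_1(\Gal_K,W^\vee)[1/p]$, whose cap product with $z$ is $\sum_i\ell_i(z(\gamma_i))$. It suffices to prove that $[\ell]=\pm[\kappa]$.

The homology is computed by a perfect complex which is compatible with base change. So we may check this over each artinian quotient $B$ of $A[1/p]$, by pairing with the classes $z\in H^1(\Gal_K,\Hom_E(\ad\rho_B,E(1)))$. Write $\delta\cup z=x\log\varepsilon$ in $H^1(\Gal_K,E\otimes B_{\dR})$, with $x\in E\otimes K$. Then $[\ell]$ pairs with $z$ to $\mathrm{Tr}_{K/\Q_p}(x)$, by (1). Kato's formula \cite[Ch.~II, Thm.~1.4.1]{Kato} says that $\langle\exp(\delta),z\rangle=\pm\mathrm{Tr}_{K/\Q_p}(x)$. We conclude by Lemma \ref{exp}.
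\end{proof}

\section{Patched representations and their singular skeletons}

We set up the patched module, construct the families we need, and state the main theorem.

\subsection{Preliminaries on Shimura varieties}

Let $F=F^+F_0$, with $F^+\neq\Q$ totally real and $F_0$ imaginary quadratic and split at $p$. Let $v$ be a place of $F$ with $F_v=K$, and let $\bar v$ be its complex conjugate. Let $\bG/\Q$ be a unitary similitude group as in \cite[\S~I.7]{HT}. It comes from a division algebra of dimension $n^2$ over $F$, which we take split at $v$. It has signature $(1,n-1)$ at one real place and $(0,n)$ at the others. Let $Z$ be its centre. The group $G$ is a direct factor of $\bG(\Q_p)$, and we fix a sufficiently small level $U^v$ in the complementary factor of $\bG(\A_f)$. The Shimura varieties $X_U$ are smooth and proper over $F$, of dimension $n-1$.

Let $S$ be a finite set of primes which contains $p$ and the primes where $F$, $\bG$ or $U^v$ is ramified or the reduction is bad. We take it so large that $Z(\A_f)=Z(\Q)Z(\Q_S)Z(\widehat\Z^S)$. Fix a residual central character and a maximal ideal $\fm$ of the spherical Hecke algebra occurring in the cohomology. Let $\rb:\Gal_F\to\GL_n(\F)$ be the associated representation, normalized so that the characteristic polynomials of Frobenius are the Hecke polynomials of the Shimura datum. Let $\widetilde F$ be the Galois closure of $F/\Q$. The following is assumed from now on.

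\begin{hypothesis}\label{hyp}
We have $p>2n+2$ and $\zeta_p\notin F$. For some subfield $\F_0\subset\F$, the projective images of $\rb$ and of $\rb|_{\Gal_{\widetilde F}}$ lie between $\PSL_n(\F_0)$ and $\PGL_n(\F_0)$.
\end{hypothesis}

In particular $H^0(\Gal_F,\ad\rb(1))=0$. A \emph{Taylor--Wiles prime of level $N\geq1$} is a prime $q\notin S$, totally split in $F$, such that $q\equiv1\bmod p^N$ and $\rb(\mathrm{Frob}_w)$ has distinct eigenvalues for every $w\mid q$. For such a $q$, fix a Borel subgroup of $\bG_{\Q_q}$ and a maximal torus $T$ in it. Each $w\mid q$ determines a conjugacy class of Hodge cocharacters, which has $n$ representatives $\mu_{w,1},\dots,\mu_{w,n}$ in $T$. Let $\nu_{w,i}$ be the sum of the roots $\alpha$ with $\langle\alpha,\mu_{w,i}\rangle=1$. Then
\begin{equation}\label{killing}
\sum_{w\mid q}\sum_{i=1}^n\mu_{w,i}\circ\nu_{w,i}=2n\quad\text{in }\End(T/Z).
\end{equation}
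Indeed, the $\mu_{w,i}$ are non-central in exactly one factor $\PGL_n$ of $\bG^{\mathrm{ad}}_{\Q_q}$, and each factor occurs for exactly two places $w$, $\bar w$. On that factor, $\mu_{w,i}\circ\nu_{w,i}$ sends $\mathrm{diag}(t_j)$ to the matrix with $t_i^n/\prod_jt_j$ in position $i$ and $1$ elsewhere on the diagonal.

Let $Q$ be a finite set of Taylor--Wiles primes. An ordering of the eigenvalues gives, together with the residual central character, a maximal ideal $\fn$ of $\co_E[Z(\Q_S)\times T(\Q_Q)]$. Let $\mathcal J_Q$ be the exact functor which takes the Jacquet module at the primes of $Q$ and localizes at $\fm$ and $\fn$. Put
\[
H_Q:=\mathcal J_Q\Big(\varinjlim_{U_Q,U_v}H^{n-1}\big(X_{U^{v,Q}U_QU_v,\overline F},E/\co_E\big)\Big).
\]

Let $R^{\mathrm{cen}}_Q$ be the local factor of $\co_E[[Z(\Q)\backslash Z(\A_f)/(Z\cap U^{v,Q})]]$ at the residual central character. Let $R^0_Q$ be the universal ring for the deformations of $\rb$ which are unramified outside $S\cup Q$ and essentially conjugate self-dual, with Teichm\"uller determinant and multiplier. Put $R_Q:=R_Q^0\ho R_Q^{\mathrm{cen}}$.

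The determinant of the Galois representation of an automorphic representation of $\bG$ is given by the central character, through class field theory. As $p\nmid n$, the universal deformation over $R^0_Q$ has a unique twist $r_Q$, by a residually trivial $R_Q^{\mathrm{cen}}$-valued character, whose determinant is given by the same formula.

\begin{proposition}\label{standard}
(1) After localization at $\fm$, the cohomology of the $X_{U,\overline F}$ is concentrated in degree $n-1$, and it is torsion free for $\co_E$-coefficients.

(2) The ring $R_Q$ acts on $H_Q$, and $H_Q\cong r_Q\otimes_{R_Q}\Pi_Q$ for a smooth $R_Q[G]$-module $\Pi_Q$.

(3) The group $Z(\Q_S)\times T(\Q_Q)$ acts on $H_Q$ through a character $\psi_Q$ with values in $R_Q^\times$. For $w\mid q\in Q$ we have $r_Q|_{\Gal_{F_w}}=\bigoplus_i\chi_{w,i}$, where
\begin{equation}\label{lgc}
\chi_{w,i}\circ\Art=\psi_Q\circ\mu_{w,i}\quad\text{up to a power of }|\cdot|_q .
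\end{equation}
\end{proposition}

In \eqref{lgc} we have fixed, once and for all, the sign of the Hodge cocharacter so that no inverse appears.

\begin{proof}
These facts are standard, and we recall the reasons. Taylor--Wiles primes exist (see Lemma \ref{TW}) and are decomposed generic, so (1) is \cite[Thm.~1.1]{CS}. By (1), the other statements can be checked at finite level and in characteristic $0$; for the tensor decomposition, see \cite[\S~5]{Sch18}. There (3) is local-global compatibility \cite{HT}.

For (2), the contribution of an automorphic representation has semisimplification $r^{\oplus a}$, where $r$ lifts $\rb$ and has distinct Hodge--Tate weights (\cite[\S~VII.1]{HT}). We have to see that it is semisimple, and we argue as in \cite{Nek}. Since $\rb$ is not induced, $r$ stays irreducible on open subgroups. By the congruence relation \cite{Wed}, every $\gamma\in\Gal_{\widetilde F}$ acts as a root of the characteristic polynomial of $r(\gamma)$. The elements $\gamma$ with $r(\gamma)$ regular semisimple are dense in an open subgroup. So a self-extension of $r$ which occurs in the cohomology, viewed as a first order deformation, has constant trace on an open subgroup. Therefore it splits.
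\end{proof}

\subsection{Patching}

\begin{lemma}\label{TW}
There are sets $Q_N$ of Taylor--Wiles primes of level $N$, of bounded cardinality, such that no non-zero class in $H^1(\Gal_{F,S},\ad^0\rb)$ or $H^1(\Gal_{F,S},\ad^0\rb(1))$ is trivial at all places above $Q_N$.
\end{lemma}

\begin{proof}
Let $F'$ be the Galois closure over $\Q$ of the extension of $F(\zeta_{p^N})$ cut out by $\ad\rb$. The last term $\cG$ of the derived series of $\Gal(F'/\widetilde F)$ is a product of copies of $\PSL_n(\F_0)$. We have $H^0(\cG,\ad^0\rb)=H^1(\cG,\ad^0\rb)=0$, by \cite{GHTT}. So a non-zero class stays non-zero on $\Gal_{F'}$, and its values there span the irreducible module $\ad^0\rb$.

Let $\gamma_0$ lift an element of $\cG$ all of whose components have distinct eigenvalues. For a suitable $\gamma\in\Gal_{F'}\gamma_0$, the class is non-zero on the procyclic group generated by $\gamma$. A prime with Frobenius close to $\gamma$ is a Taylor--Wiles prime of level $N$ which detects the class.
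\end{proof}

We write $H_N$, $\Pi_N$, $R_N$, $r_N$, $\psi_N$, $\mathcal J_N$ for the objects attached to $Q_N$. By \eqref{lgc} and the statement for $\ad^0\rb$, the image of $\psi_N$ generates a dense subalgebra of $R_N$. So the $R_N$ have a bounded number of generators. For a fixed $U_v$, the dimension of $\Pi_N[\fm_{R_N}]^{U_v}$ is bounded, by the usual comparison of Iwahori and hyperspecial levels (\cite[\S~5]{KT}). Fix a non-principal ultrafilter $\fF$, and put (cf.\ \cite{Sch18}, \cite{GN})
\[
R_\infty:=\varprojlim_k\prod_{\fF}R_N/\fm_{R_N}^k,\qquad
M_\infty:=\Big(\varinjlim_{k,U_v}\prod_{\fF}\Pi_N[\fm_{R_N}^k]^{U_v}\Big)^\vee .
\]
We have $R_\infty=R^0_\infty\ho R^{\mathrm{cen}}_\infty$. For each place $w$ above $S$, the $r_N|_{\Gal_{F_w}}$ patch to $\rho_w:\Gal_{F_w}\to\GL_n(R_\infty)$. For $x:R_\infty\to\co_E$, let $\rho_x:=x\circ\rho_v$, and let $\pi_x$ be the space of locally $\Q_p$-analytic vectors in $\Hom^{\mathrm{cont}}(M_\infty\otimes_{R_\infty,x}\co_E,E)$.

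\begin{definition}\label{family}
A \emph{$J$-family} is a local homomorphism $f:R_\infty\to A$ such that:

(i) $f\circ\rho_v$ is conjugate over $A$ to a $J$-variation;

(ii) for $w\neq v,\bar v$ above $S$, $f\circ\rho_w$ is conjugate over $A$ to a representation over $\co_E$;

(iii) $f(R_\infty^{\mathrm{cen}})\subset\co_E$.
\end{definition}

\begin{lemma}\label{lift}
Every $J$-variation with fibre $\rho_x$ at $s=0$ comes from a $J$-family with fibre $x$ at $s=0$.
\end{lemma}

\begin{proof}
Take $f=x$ on $R^{\mathrm{cen}}_\infty$. After a constant twist, the variation and the constant representations at the other places define an $A$-point of the product $\mathcal D^{\mathrm{loc}}$ of the local lifting functors at the places of $F^+$ above $S$ (as in \cite[\S~2.2]{CHT}, with fixed determinant).

Let $\mathcal D_N$ be the functor represented by $R_N^0$, with framings at these places. Let $B'\to B$ be a small extension of artinian rings. By Poitou--Tate duality and the statement for $\ad^0\rb(1)$ in Lemma \ref{TW}, the map $\mathcal D_N\to\mathcal D^{\mathrm{loc}}$ has the lifting property for $B'\to B$, provided that the local representations at $Q_N$ lift to $B'$. These are sums of characters of $\Q_q^\times$, so they lift as soon as $p^N$ kills $1+\fm_{B'}$. Hence the framed version of $R_\infty^0$ is formally smooth over $\mathcal D^{\mathrm{loc}}$, and the lemma follows.
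\end{proof}

\subsection{Families of singular skeletons}\label{Sfamily}

Fix a $J$-family $f$. Identify $F_{\bar v}$ with $K$ by complex conjugation. Then $f\circ\rho_{\bar v}$ is the twist of $(f\circ\rho_v)^\vee$ by a constant character, given by the central character. The latter is locally algebraic, because $\det(f\circ\rho_v)$ is de Rham. So $f\circ\rho_{\bar v}$ is also conjugate to a $J$-variation.

Identify $A$ with $\co_E[[\Z_p^m]]$. The module $M_A:=M_\infty\ho_{R_\infty,f}A$ is finitely generated over $A[[\GL_n(\co_K)]]$. So $\Pi_A:=\Hom^{\mathrm{cont}}(M_A,E)$ is an admissible Banach representation of $\Z_p^m\times G$. Let $\pi_A$ be its space of locally analytic vectors, and put
\[
\cS:=\sT\pi_A.
\]
This is the family of singular skeletons. Indeed, let $y$ be an $E$-point of the open polydisc and $x_y$ its image under $f$; then $\cS[s=y]=\sT\pi_{x_y}$. The centre of $G$ acts on $\cS$ by a character.

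As $\cS$ is admissible, it is an increasing union of subspaces $\cS_j^+[1/p]$ with the following properties. Each $\cS_j^+$ is a compact $\co_E$-module stable under $\Z_p^m\times\GL_n(\co_K)$, and for each $k$ an open subgroup acts trivially on $\cS_j^+/p^k$. One takes for $\cS^+_j$ the closure of the unit ball in the space of vectors which are analytic for the $j$-th congruence subgroup.

\begin{theorem}\label{main}
There are continuous $G$-equivariant endomorphisms $\nabla_1,\dots,\nabla_m$ of $\cS$ such that $s_i\nabla_j-\nabla_js_i=\delta_{ij}$.
\end{theorem}

The proof occupies \S~\ref{Srec}, \S~\ref{Ssing} and \S~\ref{Sproof}. We treat one derivation $\partial=\partial/\partial s_j$ at a time.

\section{Chern classes and a reciprocity law}\label{Srec}

In this section we work at a fixed Taylor--Wiles level and compute the Kodaira--Spencer class.

\subsection{The Kodaira--Spencer class and the Chern class}

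For each $k$, the ring $R_N/\fm_{R_N}^k$ is isomorphic to $R_\infty/\fm_{R_\infty}^k$ for $\fF$-almost all $N$, compatibly with the central parts and with the local representations at $S$. So there are integers $k(N)$, tending to infinity along $\fF$, with the following property. With $A_N:=A/\fm_A^{k(N)}$, the map $f+\epsilon\partial f$ induces a homomorphism
\[
f_N+\epsilon\partial_N:R_N\lra A_N[\epsilon].
\]
The derivation $\partial_N$ kills $R_N^{\mathrm{cen}}$. Write $r=f_N\circ r_N$, and let $\kappa_N\in H^1(\Gal_{F,S\cup Q_N},\ad r)$ be the class of this first order deformation. At $v$ and $\bar v$, it is the reduction of the class $\kappa$ of \S~2. At the other places above $S$, it is zero.

Choose a finitely generated free abelian group $L_N$ mapping to $Z(\Q_S)\times T(\Q_{Q_N})$, such that $P_N:=\co_E[L_N]$ has dense image in $R_N$. Consider the complexes of $A_N[G]$-modules
\[
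\bPi_N:=\RHom_{P_N}(A_N,\Pi_N),\qquad\bH_N:=\RHom_{P_N}(A_N,H_N).
\]
Let $\Pi_N^0$ and $H_N^0$ be their cohomology in degree $0$, and put $\cX^j_N:=\Ext^j_{A_N[G]}(\Pi_N^0,\bPi_N)$. By density, $R_N\otimes_{P_N}A_N=A_N$. So $R_N$ acts on $\bPi_N$ through $f_N$, in the derived category. Hence $\gamma\in\Gal_F$ acts on $\bH_N=\bPi_N^{\oplus n}$ by the matrix $r(\gamma)$, and
\begin{equation}\label{adjoint}
\Ext^j_{A_N[G]}\big(H_N^0,\bH_N(1)\big)=\ad r(1)\otimes_{A_N}\cX_N^j .
\end{equation}
Cup product with $H^1(L_N,A_N)$ gives a map $\alpha:\Hom(L_N,A_N)\to\cX^1_N$. Put $\dlog\psi_N:=\partial_N(\psi_N)/f_N(\psi_N)$. The \emph{Kodaira--Spencer class} is
\[
\KS_N:=\alpha(\dlog\psi_N)\in\cX_N^1 .
\]
Up to sign, it is the restriction to $\Pi_N^0$ of the connecting map of the triangle
\begin{equation}\label{triangle}
\bPi_N\lra\RHom_{P_N}(A_N[\epsilon],\Pi_N)\lra\bPi_N\lra\bPi_N[1].
\end{equation}

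The canonical bundle $\omega$ of the tower of Shimura varieties is $\bG(\A_f)$-equivariant. So it has an equivariant first Chern class $\fc$, in $H^2$ with coefficients in $\Z_p(1)$. By Proposition \ref{standard} (1), cup product with $\fc$ gives a class
\[
\fc_N\in\Ext^2_{\Gal_F\times G\times L_N}\big(H_N,H_N(1)\big).
\]

We note where $\fc_N$ is unramified. Only finitely many maximal ideals of the Hecke algebra contribute to the Jacquet module localized at $\fn$. So the localization at $\fm$ can be carried out with Hecke operators at finitely many primes, which can be chosen to avoid any given prime. Let $S_N$ be the union of $S$, $Q_N$ and one such set of primes. The whole construction extends to the smooth proper models over $\co_F[1/S_N]$, and the \'etale cohomology of this ring with $p$-torsion coefficients is that of $\Gamma_N:=\Gal_{F,S_N}$. Thus $\fc_N$ is defined over $\Gamma_N$. For $w$ not above $S\cup Q_N$, use instead Hecke operators away from $w$ and the models over $\co_{F_w}$. This shows that $\fc_N|_{\Gal_{F_w}}$ is inflated from the unramified quotient.

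The class $\fc_N$ induces an element of $\Ext^2_{A_N[\Gamma_N\times G]}(H_N^0,\bH_N(1))$. By \eqref{adjoint}, this group is an abutment of the spectral sequence with terms $H^i(\Gamma_N,\ad r(1)\otimes\cX_N^j)$. The terms with $i=0$ vanish, because $H^0(\Gal_F,\ad\rb(1))=0$. So $\fc_N$ has a well-defined leading term
\[
z_N\in H^1\big(\Gamma_N,\ \ad r(1)\otimes_{A_N}\cX_N^1\big).
\]
For a place $w$ of $F$, let $\langle\kappa_N,z_N\rangle_w\in\cX_N^1$ be the local pairing, defined as in \S~2.

\subsection{The Taylor--Wiles places}

\begin{lemma}\label{localq}
Let $w\mid q\in Q_N$. With a sign which does not depend on $w$, we have
\[
\langle\kappa_N,z_N\rangle_w=\pm\,\alpha\Big(\sum_{i=1}^n\dlog\psi_N\circ\mu_{w,i}\circ\nu_{w,i}\Big).
\]
\end{lemma}

\begin{proof}
Let $\pi_w$ be the Hodge--Tate period map on the Shimura variety over $F_w$ with infinite level at $q$. Its target is $\Fl_w\cong\mathbb P^{n-1}_{\Q_q}$. We use three known facts.

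(a) The complex $(R\pi_{w*}E/\co_E)_\fm$ is supported on the ordinary stratum $\Fl_w(\Q_q)$. Indeed, its stalks are the cohomology of Igusa varieties, and this vanishes at $\fm$ outside the ordinary stratum since $q$ is decomposed generic (\cite[Thm.~4.4.4 and the proof of Thm.~6.3.1]{CS}).

(b) Up to a Tate twist, $\omega$ is equivariantly isomorphic to the pull-back of the anticanonical bundle of $\Fl_w$ (\cite[Thm.~2.1.3]{CS}, \cite[\S~4]{RC}).

(c) Let $o\in\Fl_w(\Q_q)$. Its stabilizer acts on the stalk at $o$ through the Levi quotient, in which the Hodge cocharacter $\mu_o$ is central. The Weil group of $F_w$ acts on the stalk through $\mu_o\circ\Art^{-1}$. This is the Galois action on the ordinary Igusa tower, that is, the case of height one in \cite[\S~IV.2]{HT}.

Let $\beta$ be the $\Q_q^\times$-valued character by which $\Stab(o)\times\Gal_{F_w}$ acts on the fibre at $o$ of the line bundle in (b). Let $\Kum(\beta)\in H^2(\Stab(o)\times\Gal_{F_w},\Z_p(1))$ be its image under the boundary map of the Kummer sequence. By (a), the localized cohomology at infinite level is smoothly induced from the stalk at $o$. By (b), the action of $\fc$ on it is induced from the cup product with $\Kum(\beta)$.

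The geometric lemma filters the Jacquet module of an induced representation by exact subfunctors. There is one graded piece for each of the points $o_1,\dots,o_n$ fixed by $T$, which we number so that $\mu_{o_i}=\mu_{w,i}$. The class $\Kum(\beta)$ is represented by a $2$-extension on which the unipotent elements act trivially. So $\fc_N$ respects the filtration of $H_N$. On the $i$-th piece it is the cup product with $\Kum(\beta_i)$, where $\beta_i$ is the character of $T(\Q_q)\times\Gal_{F_w}$ on the fibre at $o_i$. We have $\beta_i|_{T}=\nu_{w,i}^{\pm1}$. By (c) and \eqref{lgc}, the $i$-th piece is $\chi_{w,i}\otimes\Pi_N$, since the $\chi_{w,i}$ are residually distinct.

The factor $\beta_i|_{\Gal_{F_w}}$ contributes a class inflated from $H^2(\Gal_{F_w},\Z_p(1))$. This lies in the next step of the filtration of the spectral sequence, so it does not affect $z_N$. Therefore the $i$-th diagonal entry of $z_N|_{\Gal_{F_w}}$ is, up to sign, the image under $\alpha$ of
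\[
\big(l\mapsto\text{the Kummer class of }\nu_{w,i}(l)\in\Q_q^\times\big)\in H^1\big(\Gal_{F_w},\Hom(L_N,\Z_p(1))\big).
\]
The class $\kappa_N|_{\Gal_{F_w}}$ is diagonal, with entries $\dlog\chi_{w,i}$. By local class field theory, the Tate pairing of $\dlog\chi_{w,i}$ with the Kummer class of $a\in\Q_q^\times$ is $\pm\dlog\chi_{w,i}(\Art(a))$. The lemma now follows from \eqref{lgc}.
\end{proof}

\begin{proposition}\label{reciprocity}
We have $2n\cdot\KS_N=\pm\big(\langle\kappa_N,z_N\rangle_v+\langle\kappa_N,z_N\rangle_{\bar v}\big)$ in $\cX^1_N$.
\end{proposition}

\begin{proof}
The local invariants of $\tr(\kappa_N\cup z_N)\in H^2(\Gamma_N,\cX_N^1(1))$ at the places above $S_N$ add up to zero. Outside $S\cup Q_N$ both classes are unramified, so the invariant vanishes. At the places above $S$ other than $v$ and $\bar v$, the class $\kappa_N$ vanishes. Finally, $\dlog\psi_N$ is trivial on the centre. So by Lemma \ref{localq} and \eqref{killing}, the places above $Q_N$ contribute $\pm2n\,\alpha(\dlog\psi_N)$.
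\end{proof}

\section{Chern classes in the singular block}\label{Ssing}

We now let $N$ vary. For a sequence $(C_N)$ of complexes of sheaves, uniformly bounded below, put
\[
\cP(C_N):=\RHom\Big(\Q_p/\Z_p,\ \prod_\fF C_N\Big)[1/p],\qquad\text{where }\prod_\fF=\varinjlim_{I\in\fF}\prod_{N\in I}.
\]
This is a triangulated functor of the sequence. It vanishes if, for each $i$, the $H^i(C_N)$ are killed by a power of $p$ independent of $N$.

By the definition of $M_\infty$, the smooth representation $M_A^\vee$ maps to $\prod_\fF\Pi^0_N$. Taking Tate modules, we get an $E[s][G]$-linear map
\[
\iota:\cS\hookrightarrow V\otimes_E\Pi_A\lra V\otimes_E\cP(\Pi_N^0).
\]
The goal of this section is the following.

\begin{proposition}\label{vanishing}
For $w\in\{v,\bar v\}$, the composition
\[
\cS\xrightarrow{\ \iota\ }V\otimes\cP(\Pi_N^0)\xrightarrow{\ \langle\kappa_N,z_N\rangle_w\ }V\otimes\cP(\bPi_N)[1]
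\]
is zero in the derived category of $E[s][G]$-modules.
\end{proposition}

Fix $w$, identify $F_w$ with $K$, and let $C$ be its completed algebraic closure. We regard the Shimura varieties as adic spaces over $K$, and we use the $v$-topology. Fix also $\sigma\in J$. A subscript $\sigma$ denotes the $\sigma$-component of an $E\otimes_{\Q_p}K$-module.

\subsection{Sen weights}

Put $\bL_j^+:=\Hom^{\mathrm{cont}}(\cS^+_j,\co_E)$ and $\bL_j:=\bL_j^+[1/p]$. An open subgroup acts trivially on $\bL_j^+/p$, so $\bL_j$ is a locally analytic Banach representation of $\GL_n(\co_K)$. For an open subgroup $U_v\subset\GL_n(\co_K)$, it defines a sheaf on $X:=X_{U^vU_v}$.

\begin{lemma}\label{sen}
There is an integer $k_0$ with the following property. For all $j$ and $U_v$, every vector bundle $\mathcal E$ on $X$, every affinoid open $W\subset X$ and every integer $k\neq k_0$,
\[
R\Gamma\big(W,\ \bL_j\ho_{\Q_p}(\mathcal E\otimes\widehat\co)(k)\big)_\sigma=0 .
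\]
\end{lemma}

\begin{proof}
We may assume that $W$ is small and that $\mathcal E$ is trivial. Let $U_p\subset\bG(\Q_p)$ be the level at $p$, which acts on $\bL_j$ through $U_v$. Let $W_\infty\to W_C$ be the associated $U_p$-torsor. Let $\ug=\mathrm{Lie}\,\bG_C$, and let $\mathfrak l$ be the centralizer of the Hodge cocharacter $\mu$ in $\ug$. We use the following results of \cite[\S~6.2, \S~7]{RC}.

(a) The derived locally analytic vectors of $R\Gamma(W_\infty,\widehat\co)$ are $\co^{\la}(W_\infty)$, in degree $0$.

(b) The nilpotent radical of the Hodge--Tate parabolic subalgebra kills $\co^{\la}$. Consequently the centre of $\mathrm U(\mathfrak l)$ acts on $\co^{\la}$, and the centre of $\mathrm U(\ug)$ acts through it by the Harish-Chandra homomorphism.

(c) The Galois representation $\co^{\la}(W_\infty)$ admits a decompletion by locally analytic vectors. Its Sen operator $\theta_{\mathrm{Sen}}$ is the action of $\pm d\mu\in\mathfrak l$.

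By (a), and by the projection formula for locally analytic vectors (\cite{RR}), the complex in the lemma is
\[
R\Gamma\big(\Gal_K\times U_p,\ \bL_j\ho\,\co^{\la}(W_\infty)(k)\big)_\sigma .
\]
By (c), $\theta_{\mathrm{Sen}}+k$ is nilpotent on its cohomology.

By (b), $\theta_{\mathrm{Sen}}$ is a root of a monic polynomial of degree $n$ over the centre of $\mathrm U(\ug)$. At a Harish-Chandra parameter $\lambda$, the roots of this polynomial are the numbers $\pm\langle\lambda,\mu'\rangle$ plus a common constant, where $\mu'$ runs over the Weyl conjugates of $\mu$. Now $\mu$ is central in every factor of $\ug$ except the factor $\mathfrak{gl}_n$ attached to the inclusion $K\subset C$. On the $\sigma$-component, this factor acts on $\bL_j$ as $\mathfrak{gl}_n\otimes_{K,\sigma}E$. So the coefficients of the polynomial only involve $\cZ_\sigma$ and the centre of $\ug$.

By Wigner's lemma, these act on the cohomology by the scalars by which they act on $\cS$. The Harish-Chandra parameter of $\chi_{-\theta}$ is fixed by the Weyl group. So the $n$ roots coincide, and their common value is independent of $j$, $U_v$ and $W$. The cohomology vanishes unless $-k$ is this value.
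\end{proof}

\subsection{Patched period sheaves}

Let $\Fl\cong\mathbb P^{n-1}_K$ be the flag variety at $w$. For a level $U_Q$ at $Q_N$, let $X_{U_Q,\infty}$ be the Shimura variety with infinite level in $G$. The other factors of $\bG(\Q_p)$ act trivially on $\Fl$, so the Hodge--Tate period map gives
\[
\pi_{U_Q}:[X_{U_Q,\infty}/G]\lra[\Fl/G].
\]
This map is invariant under the centre and under the Hecke correspondences away from $p$. Let $\A_M:=\A_{\inf}/\Fil^M$, and put
\[
\cK_M:=\cP\Big(\RHom_{P_N}\big(A_N,\ \mathcal J_N\varinjlim_{U_Q}R\pi_{U_Q*}(\A_M\otimes_{\Z_p}E/\co_E)\big)\Big)[n-1],\qquad\cK:=R\varprojlim_M\cK_M.
\]
Then $\cK$ is a complex of $E[s]\otimes_{\Q_p}\bB_{\dR}^+$-modules on $[\Fl/G]$. It is complete for the filtration of $\bB^+_{\dR}$, and $\cK/\Fil^M=\cK_M$. Cup product with $\fc$ gives a linear map $\cK\to\cK(1)[2]$.

The space $\Fl_C$ is quasi-compact and quasi-separated, so $R\Gamma(\Fl_C,-)$ commutes with the operations defining $\cK_M$. Apply the primitive comparison theorem \cite[Thm.~5.1]{Sch13} at each finite level. An almost zero $A_{\inf}/\Fil^M$-module is killed by $p^M$, so the errors disappear under $\cP$. We obtain
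\begin{equation}\label{comparison}
R\Gamma(\Fl_C,\cK_M)\cong\cP\big(\bH_N\otimes_{\Z_p}A_{\inf}/\Fil^M\big).
\end{equation}
This is $\Gal_K\times G$-equivariant, and it identifies $\fc$ with $(\fc_N\otimes1)_N$.

By a \emph{lattice} we mean a $G$-equivariant locally free $E\otimes\bB^+_{\dR}$-lattice in $V\otimes_{\Q_p}\bB_{\dR}$ on $\Fl$. For a lattice $\Lambda$, or a quotient of two lattices, put
\[
\Psi(\Lambda):=\RHom_{[\Fl/G],\,E[s]}\big(\cS,\ \cK\otimes^L_{E\otimes\bB_{\dR}^+}\Lambda\big)_\sigma .
\]
Multiplication by $t$ identifies $\Lambda(1)$ with $\Fil^1\bB_{\dR}^+\cdot\Lambda$. So $\fc$ gives maps, natural in $\Lambda$,
\begin{equation}\label{raise}
t\fc:\Psi(\Lambda)\lra\Psi(\Fil^1\bB_{\dR}^+\cdot\Lambda)[2]\lra\Psi(\Lambda)[2].
\end{equation}

Besides $V\otimes\bB_{\dR}^+$, there is the tautological lattice $\Lambda_0$. It comes from the identification of $\Fl$ with a minuscule Schubert cell in the $B^+_{\dR}$-Grassmannian (\cite[\S~3.4]{CS}). Put $\Lambda_k:=\Fil^k\bB_{\dR}\cdot\Lambda_0$. The pull-back of $\Lambda_0/\Lambda_1$ to $X_{U^vU_v}$ is $V_{\dR}\otimes\widehat\co$, where $V_{\dR}$ is the de Rham bundle attached to $V$. More precisely, $\Lambda_0/\Lambda_1$ has a finite equivariant filtration whose graded pieces $\cV$ are Tate twists of homogeneous vector bundles on $\Fl$, and these pull back to the sheaves $\gr^iV_{\dR}\otimes\widehat\co$, \emph{with no Tate twist} (\cite[Thm.~7.6, Prop.~7.9]{Sch13}, \cite[\S~2.3]{CS}).

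\begin{lemma}\label{pure}
We have $\Psi(\Lambda_k/\Lambda_{k+1})=0$ for $k\neq k_0$.
\end{lemma}

\begin{proof}
We make four reductions. The Koszul resolution lets us forget the $E[s]$-linearity. We may replace $\Lambda_k/\Lambda_{k+1}$ by $\cV(k)$, with $\cV$ as above. The terms of the \v Cech nerve of $[\Fl/\GL_n(\co_K)]\to[\Fl/G]$ are disjoint unions of stacks $[\Fl/U_v]$ with $U_v$ open in $\GL_n(\co_K)$, so we may replace $G$ by such a $U_v$. Finally, $\cS$ is the colimit of the $\cS_j^+[1/p]$, so we may replace it by $\cS_j^+$.

Choose a $\GL_n(\co_K)$-equivariant locally free $\co_E\otimes\widehat\co^+$-lattice $\cV^+\subset\cV$. Let $\cG$ be the sheaf $\bL_j^+\ho_{\co_E}\cV^+(k)$ on $X=X_{U^vU_v}$. As $\cS_j^+$ is compact, $\RHom_{U_v\times\Gal_K}(\cS_j^+,-)$ commutes with products, and with filtered colimits of solid complexes which are uniformly bounded below. So the complex to be computed is, up to a shift, the $\sigma$-component of
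\[
\cP\Big(\RHom_{P_N}\big(A_N,\ \mathcal J_N\varinjlim_{U_Q}R\Gamma(X_{U^{v,Q_N}U_QU_v},\ \cG\otimes E/\co_E)\big)\Big).
\]
Let $e_\sigma\in\co_E\otimes\co_K$ be a non-zero multiple of the idempotent of $\sigma$. It is enough to show that, for each $i$, the groups $e_\sigma H^i(X',\cG)$ are killed by a single power of $p$, when $X'\to X$ runs over the covers obtained by shrinking the level away from $p$. Indeed, all the operations above preserve such bounds, degree by degree.

Cover $X$ by finitely many affinoids $W$, each of which specializes into an affine open subset of a proper integral model at $w$ (\cite[\S~III.4]{HT}). Their intersections have the same property. The module $e_\sigma H^i(W,\cG)$ is derived $p$-complete, and it is $p$-power torsion by Lemma \ref{sen}. So it is killed by a power of $p$ (\cite[Tag 0CQY]{Stacks}).

A cover $h:X'\to X$ as above is pulled back from a finite \'etale cover of the integral model. So $h_*\widehat\co^+$ is a direct summand of a finite free $\widehat\co^+$-module on each $W$. Hence $h_*h^*\cG|_W$ is a direct summand of a finite sum of copies of $\cG|_W$, and the same power of $p$ kills $e_\sigma H^i(h^{-1}W,\cG)$. The \v Cech spectral sequence gives the required bound.
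\end{proof}

\begin{corollary}\label{zero}
The map $t\fc$ is zero on $\varinjlim_a\Psi(V\otimes\Fil^{-a}\bB_{\dR})$.
\end{corollary}

\begin{proof}
The lattices $V\otimes\Fil^{-a}\bB_{\dR}$ and $\Lambda_{-a}$ are mutually cofinal. So by Lemma \ref{pure} the colimit is $\Psi(\Lambda_{k_0})$. By the same lemma and completeness, $\Psi(\Lambda_{k_0+1})=0$. By \eqref{raise}, $t\fc$ factors through $\Psi(\Lambda_{k_0+1})[2]$.
\end{proof}

\subsection{Vanishing of the local terms}

\begin{proof}[Proof of Proposition \ref{vanishing}]
Put $\rho_A=f\circ\rho_w$. Write the element $\delta$ of Lemma \ref{exp} as a finite sum of terms $e\otimes e^\vee$, with $e\in D_{\dR}(\rho_A)_\sigma$, $e^\vee\in D_{\dR}(\rho_A^\vee)_\sigma$ and $\sigma\in J$. Choose $a$ such that all the $e$ and $e^\vee$ have coefficients in $t^{-a}B_{\dR}^+$.

As $\Gal_K$-modules, $H_N^0=\rho_A\otimes_A\Pi_N^0$. Modulo each power of $t$, the vector $e$ has a denominator which does not depend on $N$. So by \eqref{comparison}, the $\Gal_K$-invariant map $e\otimes\iota$ is an element of $H^0\Psi(V\otimes\Fil^{-a}\bB_{\dR})$. By Corollary \ref{zero}, after increasing $a$ we have $t\fc(e\otimes\iota)=0$ for all the terms.

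Put $\sB:=t^{-a}B_{\dR}^+/t^{a+1}B_{\dR}^+$. Let $\sB^+$ be a Galois stable lattice in it, and put
\[
\mathcal Y:=\Ext^1_{E[s][G]}\big(\cS,\ V\otimes\cP(\bH_N\otimes\sB^+)\big).
\]
We restrict the identity $t\fc(e\otimes\iota)=0$ from $\Gal_K$ to the free group $\Phi$. Since $\Phi$ has cohomological dimension $1$, there is an injection
\[
H^1(\Phi,\mathcal Y)\hookrightarrow\Ext^2_{E[s][\Phi\times G]}\big(\cS,\ V\otimes\cP(\bH_N\otimes\sB^+)\big).
\]
For the same reason, the restriction to $\Phi$ of $\fc_N:H_N^0\to\bH_N(1)[2]$ is the image of the cocycle $(z_N(\gamma_i))_i$. By naturality, the restriction of $t\fc(e\otimes\iota)$ is the image of the cocycle whose value at $\gamma_i$ is $t\,z_N(\gamma_i)(e\otimes\iota)\in\mathcal Y$. So there is $y\in\mathcal Y$ with
\begin{equation}\label{coboundary}
t\,z_N(\gamma_i)(e\otimes\iota)=(\gamma_i-1)y\qquad(1\leq i\leq g).
\end{equation}

Take forms $u_i$ on $t^{-2a}B_{\dR}^+/tB_{\dR}^+$ as in Lemma \ref{cycle}. Then $u_i\circ e^\vee$ is a bounded $A$-linear form on $\rho_A\ho\sB$. After multiplication by a fixed power of $p$, it gives maps $\bH_N\otimes\sB^+\to\bPi_N$ for all $N$. Hence it gives a map from $\mathcal Y$ to $\Ext^1_{E[s][G]}(\cS,V\otimes\cP(\bPi_N))$. The vector $e^\vee$ is invariant, and $\gamma_i$ acts on $\bH_N=\bPi_N^{\oplus n}$ by the matrix $\rho_A(\gamma_i)$. So $\sum_iu_i\circ e^\vee\circ(\gamma_i-1)=0$ on $\mathcal Y$.

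Apply $u_i\circ e^\vee$ to \eqref{coboundary}, and sum over $i$ and over the terms of $\delta$. We get
\[
\cP\Big(\sum_i\ell_i\big(z_N(\gamma_i)\big)\Big)\circ\iota=0 .
\]
The integer $b$ in Lemma \ref{cycle} (2) does not depend on $N$, so this is the assertion.
\end{proof}

\section{Independence of the Hodge filtration}\label{Sproof}

\subsection{The connection}

\begin{proof}[Proof of Theorem \ref{main}]
By Propositions \ref{reciprocity} and \ref{vanishing}, $\cP(\KS_N)\circ\iota=0$. By the triangle \eqref{triangle}, $\iota$ therefore lifts to an $E[s][G]$-linear map
\[
\widetilde\iota:\cS\lra V\otimes_{\co_E}\varprojlim_k\prod_\fF\Hom_{R_N}(A_N[\epsilon],\Pi_N)[p^k].
\]
Let $M_{A[\epsilon]}$ be the base change of $M_\infty$ along $f+\epsilon\partial f$, and let $\Pi_{A[\epsilon]}$ be the dual Banach space. We claim that $\widetilde\iota$ is a continuous map into $V\otimes\Pi_{A[\epsilon]}$.

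Fix a $\GL_n(\co_K)$-stable lattice in $V$. Since $\cS_j^+$ is compact, some multiple $p^b\widetilde\iota$ is integral on it. An open subgroup $U_v$ and a power of $\fm_A$ act trivially on $\cS_j^+/p^k$, and we may assume that $U_v$ acts trivially on the lattice of $V$ modulo $p^k$. So, modulo $p^k$, the coordinates of the vectors in $p^b\widetilde\iota(\cS_j^+)$ are fixed by $U_v$ and killed by a power of $\fm_A$. As $U_v$ is topologically finitely generated, they are represented by sequences of such vectors. By the definition of $M_\infty$, they lie in $M_{A[\epsilon]}^\vee$. Thus $\widetilde\iota$ takes values in $V\otimes\Pi_{A[\epsilon]}$ and is bounded on each $\cS_j^+$. This proves the claim.

The automorphism $a+b\epsilon\mapsto a+(b+\partial a)\epsilon$ of $A[\epsilon]$ identifies $M_{A[\epsilon]}$ with $M_A\oplus\epsilon M_A$, as representations of $G$. Under this identification, $s_i$ acts as $s_i-\epsilon\partial s_i$. Dually, $\Pi_{A[\epsilon]}=\Pi_A\oplus\Pi_A$, with
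\[
s_i\cdot(u,u')=\big(s_iu,\ s_iu'-(\partial s_i)u\big).
\]
So $\widetilde\iota(u)=(u,\nabla u)$ for a continuous $G$-equivariant map $\nabla:\cS\to V\otimes\Pi_A$ with $s_i\nabla-\nabla s_i=\partial s_i$. The map $\widetilde\iota$ is $\Z_p^m\times G$-equivariant, so it preserves locally analytic vectors and the action of the $\cZ_\sigma$. Hence $\nabla$ is a continuous endomorphism of $\cS$.
\end{proof}

\subsection{Consequences}

Let $B=E[s]/I$ be a local artinian algebra supported at $s=0$, and let $B^*$ be its $E$-dual. Then $\pi_B:=\pi_A[I]$ is the restriction of the family to $\mathrm{Spec}\,B$. Put $x=x_0$.

\begin{corollary}\label{formal}
There is a $B[G]$-linear topological isomorphism $\sT\pi_B\cong\sT\pi_x\otimes_EB^*$.
\end{corollary}

\begin{proof}
Let $s_i$ act on $E[y_1,\dots,y_m]$ by $\partial/\partial y_i$. This module is the injective hull of $E$. The $G$-equivariant map
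\[
\sT\pi_x\otimes E[y]\lra\cS[(s)^\infty],\qquad u\otimes y_1^{a_1}\cdots y_m^{a_m}\longmapsto\nabla_1^{a_1}\cdots\nabla_m^{a_m}u,
\]
is $E[s]$-linear by Theorem \ref{main}. Its source is an injective module, and it is bijective on socles. So it is bijective. On the $I$-torsion it is a continuous bijection of admissible representations, hence a topological isomorphism.
\end{proof}

Fix a uniform open subgroup $U_0\subset G$ and $\eta\in(1/p,1)\cap p^\Q$. Let $D_\eta(U_0)$ be the corresponding Banach completion of the distribution algebra $D(U_0)$ (\cite[\S~4]{ST}). For an admissible representation $\pi$, the space of \emph{$\eta$-analytic vectors} is the Banach space
\[
\pi^{(\eta)}:=\big(D_\eta(U_0)\otimes_{D(U_0)}\pi^*\big)^*\subset\pi .
\]
These spaces exhaust $\pi$. Let $\pi^{\langle\eta\rangle}:=\sum_{g\in G}g\pi^{(\eta)}$.

\begin{corollary}\label{analytic}
For every $\eta$ there is a neighbourhood of $0$ such that, for each $y$ in it, there is a $G$-equivariant isomorphism $(\sT\pi_{x})^{\langle\eta\rangle}\cong(\sT\pi_{x_y})^{\langle\eta\rangle}$. It restricts to an isomorphism of Banach spaces on the $\eta$-analytic vectors.
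\end{corollary}

\begin{proof}
Define $\cS^{(\eta)}$ in the same way, for the group $\Z_p^m\times U_0$. The transpose of $\nabla_j$ satisfies the Leibniz rule on the finitely generated $D(\Z_p^m\times U_0)$-module $\cS^*$, with respect to the derivation $\partial/\partial s_j$. This derivation is bounded on $D_\eta(\Z_p^m\times U_0)$. So the transpose extends to a bounded operator on the base change of $\cS^*$ to this algebra. Dually, $\nabla_j$ preserves $\cS^{(\eta)}$ and is bounded on it.

For small $y$, the operator $\tau_y:=\exp(y_1\nabla_1)\cdots\exp(y_m\nabla_m)$ is therefore an automorphism of $\cS^{(\eta)}$. It satisfies $s_i\tau_y=\tau_y(s_i+y_i)$. So it maps $\cS^{(\eta)}[s=0]=(\sT\pi_x)^{(\eta)}$ isomorphically onto $\cS^{(\eta)}[s=y]=(\sT\pi_{x_y})^{(\eta)}$. The $\nabla_j$ commute with $G$. Hence the series defining $\tau_y$ and its inverse converge in $\cS$ on all of $\sum_gg\cS^{(\eta)}$, and their sums commute with $G$.
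\end{proof}

Finally, take $J=\Sigma_K$. Suppose that $\pi_x$ has the infinitesimal character $\chi_\lambda$, where $\lambda+\theta$ is integral and dominant (cf.\ \cite{DPS}), and take $V=L(\lambda+\theta)^\vee$. The wall-crossing $\Theta$ of $\pi_x$ is the generalized $\chi_\lambda$-eigenspace of $\sT\pi_x\otimes V^\vee$. The counit $\Theta\to\pi_x$ is induced by $V\otimes V^\vee\to E$.

\begin{corollary}\label{wall}
The counit extends to a $B[G]$-linear map $\Theta\otimes_EB^*\to\pi_B$, which is surjective if the counit is.
\end{corollary}

\begin{proof}
Compose the isomorphism of Corollary \ref{formal} with $\sT\pi_B\otimes V^\vee\to\pi_B$. The resulting map induces the counit on the socles over $B$. Suppose the counit is surjective, and choose a subspace $\Theta'\subset\Theta$ which maps bijectively onto $\pi_x$. Then $\Theta'\otimes B^*\to\pi_B$ is bijective on socles, and its source is an injective $B$-module. So it is bijective.
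\end{proof}

\begin{remark}
If there is an $\eta$ such that $\sT\pi_{x_y}=(\sT\pi_{x_y})^{\langle\eta\rangle}$ for all small $y$, then Corollary \ref{analytic} shows that the singular skeleton itself is constant near $x$. We have not proved this finite generation property.
\end{remark}

\end{document}
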